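# APPROXIMATELY EXCLUDING A NON-PLANAR GRAPH

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

Fix a proper minor-closed class $\mathcal C$ of graphs. Given a graph $G$, we wish to delete as few vertices as possible so that what remains belongs to $\mathcal C$. If $\mathcal C$ excludes a planar graph, this minimum is known to be approximable within a constant factor in polynomial time. For classes containing all planar graphs the question has been open, even when $\mathcal C$ is the class of planar graphs itself.

We give a randomized polynomial-time constant-factor approximation algorithm for every proper minor-closed class. The main step extends low-diameter decompositions from paths to linkages. Roughly, a bounded number of such decompositions suffice to ensure that every surviving system of $k$ disjoint paths can be replaced by a short system with the same ends. The proof uses the Unique Linkage Theorem.

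The same step shows that the minimum number of deleted vertices is $O(\nu\log\nu)$, where $\nu$ is the fractional packing number of subgraphs outside $\mathcal C$. This is best possible whenever $\mathcal C$ contains all forests.

## 1 Introduction

The excluded clique minor theorem of Robertson and Seymour [RS16], reproved with explicit constants by Kawarabayashi, Thomas and Wollan [KTW], describes the graphs with no $H$ minor. This paper concerns graphs that are only close to having no $H$ minor, and the problem of finding the vertices responsible.

Graphs are finite and simple. A class of graphs is *minor-closed* if it contains every minor of each of its members, and *proper* if it is non-empty and omits some graph. Let $\mathcal C$ be a proper minor-closed class. A *$\mathcal C$-transversal* of $G$ is a set $S\subseteq V(G)$ with $G-S\in\mathcal C$, and $\tau_{\mathcal C}(G)$ is the least size of such a set. Computing $\tau_{\mathcal C}$ is NP-hard whenever $\mathcal C$ is infinite [LY]. We ask for which classes it can be approximated within a constant factor in polynomial time.

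The edgeless graphs and the forests give the vertex cover and feedback vertex set problems, for which the ratio two is attainable. Fomin, Lokshtanov, Misra and Saurabh [FLMS] found a broad generalization.

**Theorem 1.1.** *If a minor-closed class $\mathcal C$ excludes a planar graph, then $\tau_{\mathcal C}$ has a randomized polynomial-time constant-factor approximation.*

Gupta, Lee, Li, Manurangsi and Włodarczyk [GLLMW] later gave a deterministic algorithm. Both proofs depend on the fact that the members of such a class have bounded tree-width [RS5], and neither applies when every excluded minor is non-planar.

The first such case is *minimum planarization*, where $\mathcal C$ is the class of planar graphs. Following work of Chekuri and Sidiropoulos [CS] on graphs of bounded degree, Kawarabayashi and Sidiropoulos [KS] proved the following.

**Theorem 1.2.** *Minimum planarization on $n$-vertex graphs can be approximated within $O(n^{\varepsilon})$ in polynomial time for each fixed $\varepsilon>0$, and within $\log^{O(1)}n$ in quasi-polynomial time.*

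Jansen and Włodarczyk [JW] replaced $n$ by the optimum in both ratios. For general $\mathcal C$ there are exact algorithms whose running time is exponential in a polynomial of the optimum [SST]. As far as we know, no polynomial-time algorithm with even a polylogarithmic ratio was available for any proper minor-closed class containing all planar graphs.

### 1.1 The Approximation Theorem

Our objective is to remove the planarity hypothesis from Theorem 1.1.

**Theorem 1.3.** *For every proper minor-closed class $\mathcal C$ there are a constant $\alpha$ and a randomized algorithm with the following specification. Given a graph $G$, it runs in expected polynomial time and always returns a $\mathcal C$-transversal of size at most $\alpha\,\tau_{\mathcal C}(G)$.*

The constant is very large, and we make no attempt to optimize it. The theorem concerns the number of deleted vertices; we do not prove a version with vertex costs.

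The natural relaxation assigns lengths to the vertices so that every subgraph outside $\mathcal C$ has length at least one. There are two obstacles to rounding it. First, cutting $G$ into pieces of small diameter does not destroy those subgraphs. A minor may need several disjoint paths, whereas small diameter supplies only one short path at a time. We overcome this in Sections 3–5. Second, the relaxation has a logarithmic integrality gap. We overcome this in Sections 6 and 7, using inequalities derived from dense minors.

### 1.2 In the context of the Graph Minors series

We use the structure theorem through one of its principal consequences, the Unique Linkage Theorem [RS21, RS22, KW]. The explicit bounds of [KTW] were made polynomial by Gorsky, Seweryn and Wiederrecht [GSW], and an explicit bound for vital linkages was recently obtained in [CGKTW].

Our proof also gives a packing and covering theorem. Robertson and Seymour [RS5] showed that $H$ minors have the Erdős–Pósa property precisely when $H$ is planar. In that case the optimal bound is $O(\nu\log\nu)$ [CHJR]. For arbitrary $H$, Thomas conjectured a half-integral version. Liu [Liu] proved it, and Paul, Protopapas, Thilikos and Wiederrecht [PPTW] gave explicit bounds.

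We determine the correct bound for the weaker fractional version. Let $\nu_{\mathcal C}(G)$ be the largest total weight that can be placed on subgraphs of $G$ not in $\mathcal C$ so that each vertex receives weight at most one.

**Theorem 1.4.** *Let $\mathcal C$ be a proper minor-closed class.*

1. *There is a constant $a$ such that $\tau_{\mathcal C}(G)\le a\,\nu_{\mathcal C}(G)\log(\nu_{\mathcal C}(G)+1)$ for every graph $G$.*
2. *For every $t$ there is a constant $a_t$ such that $\tau_{\mathcal C}(G)\le a_t\,\nu_{\mathcal C}(G)$ for every graph $G$ with no $K_t$ minor.*
3. *If $\mathcal C$ contains all forests, then the first bound is tight up to the value of $a$.*

The paper is arranged as follows.

- Theorem 2.5 is the decomposition theorem for linkages. Its proof occupies Sections 3 to 5.
- Theorem 2.6 is the rounding step. It is proved in Section 6.
- Theorem 1.3 is deduced in Section 7, and Theorem 1.4 in Section 8.

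Several devices are borrowed. Minimizing a linkage against a fixed system of paths is standard in this area; see [GST]. Separating sets by increasing lengths is the idea behind length-constrained expander decompositions [HRG]. We also use closest minimum cuts, as in [Mar], and the grouping of terminals along a spanning tree,ants as in [CKS]. Section 6 adapts the star contractions of [CHW] and the fraternal augmentations of [NO]. Density inequalities for feedback vertex set appear in [CGHW], and repeatedly improving a known solution is the strategy of [GLLMW].

### 1.3 Algorithmic applications

Theorem 1.3 gives constant-factor approximations for minimum planarization, for deletion to any fixed surface, for deletion to the linklessly embeddable graphs, and for deletion to the $K_t$-minor-free graphs. In graphs of bounded degree it also gives one for planarization by edge deletion: delete all edges incident with the transversal.

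An approximation algorithm for $H$-minor-free graphs can now be run on an arbitrary graph, after setting aside a number of vertices within a constant factor of the least possible.

## 2 Notation and the full statement of the Decomposition Theorem

### 2.1 Linkages

A *linkage* is a set of pairwise disjoint paths, which we identify with its union. One-vertex paths are allowed. Its *order* is the number of paths. Two linkages are *equivalent* if their paths have the same sets of ends.

We use the Unique Linkage Theorem in the form given in [KW]; see also [GKMW, Theorem 5.11].

**Theorem 2.1.** *For every $k$ there is an integer $w(k)$ with the following property. Let $L$ be a linkage of order at most $k$ in a graph $G$. If every linkage in $G$ equivalent to $L$ contains all vertices of $G$, then $G$ has tree-width at most $w(k)$.*

We also need the algorithms of [RS13].

**Theorem 2.2.** *For fixed $k$, one can find in polynomial time a linkage of order at most $k$ with prescribed ends, if one exists. For a fixed graph $F$, one can find in polynomial time a subgraph that is a subdivision of $F$, if one exists.*

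**Lemma 2.3.** *For every proper minor-closed class $\mathcal C$ there is an integer $k$ such that the following holds. Given a subgraph $G'$ of a graph $G$, one can decide in polynomial time whether $G'\in\mathcal C$. If not, one can find a linkage $L$ in $G'$ of order at most $k$ such that $G[V(L')]\notin\mathcal C$ for every linkage $L'$ in $G$ equivalent to $L$.*

*Proof.* The class $\mathcal C$ has finitely many excluded minors [RS20]. Hence there is a finite set $\mathcal F$ such that a graph lies outside $\mathcal C$ exactly when it contains a subdivision of a member of $\mathcal F$. Search for such a subdivision in $G'$ using Theorem 2.2. Let $L$ consist of its branch vertices, as one-vertex paths, and the non-empty interiors of its subdivided edges. Any equivalent linkage, together with the edges of the subdivision incident with branch vertices, is a subdivision of the same member of $\mathcal F$. ∎

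### 2.2 Lengths and cuts

For a function $x$ on $V(G)$ and a set or subgraph $A$, let $x(A)$ be the sum of $x$ over the vertices of $A$, and let $|x|=x(V(G))$. A *length function* is a positive rational function on $V(G)$. The *$x$-distance* between two vertices is the minimum of $x(P)$ over all paths $P$ joining them; both ends are counted.

An *$x$-cut* is a set $D\subseteq V(G)$ such that any two vertices in the same component of $G-D$ have $x$-distance at most one **in $G$**.

Running times are measured in the size of the graph and the encoding length of the length functions. All other parameters are fixed.

The next result is the strong-diameter form, due to Abraham, Gavoille, Gupta, Neiman and Talwar [AGGNT], of a theorem of Klein, Plotkin and Rao [KPR]. It is the only source of randomness in our algorithm.

**Theorem 2.4.** *For every $t$ there is a constant $\beta$ with the following property. Given a graph with no $K_t$ minor, positive edge lengths, and $\Delta>0$, one can sample in polynomial time a partition of the vertices such that*

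- *every part induces a connected subgraph of diameter at most $\Delta$, and*
- *for every vertex $v$ and $\rho\ge0$, the ball of radius $\rho$ about $v$ meets more than one part with probability at most $\beta\rho/\Delta$.*

### 2.3 The Decomposition Theorem and the rounding step

If $D$ is an $x$-cut, then every path of $G-D$ can be replaced by a short path of $G$ with the same ends. The following theorem achieves this for linkages, at the cost of a bounded number of cuts.

**Theorem 2.5.** *For every $k$ there are constants $J,C$ and a polynomial-time procedure with the following specification. It is given a graph $G$ and a length function $x$. It asks $J$ times for a $y$-cut of $G$, each time for a length function $y\ge x$ with $|y|\le C|x|$. It returns a set $S$ consisting of the answers and at most $C|x|$ further vertices.*

*Whichever cuts are supplied, every linkage of order at most $k$ in $G-S$ is equivalent to a linkage $L'$ in $G$ with $x(L')\le1/2$. Given the former linkage, $L'$ can be found in polynomial time.*

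**Definition.** Let $\mathcal C$ be fixed. A *witness against $x$* is a non-empty family of vertex sets, with repetition allowed, such that every member $W$ satisfies $x(W)\le1$, and every $\mathcal C$-transversal of $G$ meets at least half of the members.

**Theorem 2.6.** *For every proper minor-closed class $\mathcal C$ there are a constant $C$ and an algorithm running in expected polynomial time with the following specification. Given $G$, a $\mathcal C$-transversal $R$ and a length function $x$, it returns either a witness against $x$, or a $\mathcal C$-transversal of size at most $|R|/2+C|x|$.*

Our proof deletes certain separating vertices regardless of their length, so it does not accommodate vertex costs. We expect that this can be remedied.

**Conjecture 2.7.** *Theorem 1.3 remains true when the vertices have non-negative costs and we minimize the total cost of the transversal.*

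## 3 Separating the essential vertices

In this section $L$ is a linkage of order at most $k$ in a graph $G$, where $k\ge1$. A vertex is *essential* if it belongs to every linkage in $G$ equivalent to $L$. A set $B$ is *avoidable* if $G[B]$ is connected and $G-B$ has a linkage equivalent to $L$. Thus an avoidable set contains no essential vertex.

Theorem 2.1 treats the case when all vertices are essential. We show that in every graph the essential vertices can be split apart by a bounded separator.

**Lemma 3.1.** *There is an integer $\omega=\omega(k)$ such that the following holds. Let $\mathcal I$ be a set of disjoint subpaths of $L$ covering $V(L)$, each of which is met by every linkage in $G$ equivalent to $L$. Call the members of $\mathcal I$ and the components of $G-V(L)$ the* parts. *Then for every $Y\subseteq V(G)$ one can delete at most $\omega$ parts so that each remaining component contains at most $|Y|/(2k)$ vertices of $Y$.*

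*Proof.* Contract every part to a vertex. Let $\Gamma$ be the resulting graph and $L'$ the image of $L$. The vertices of $\Gamma$ outside $L'$ form an independent set.

We claim that the tree-width of $\Gamma$ is bounded in terms of $k$. Otherwise, by the grid theorem [RS5], $\Gamma$ contains a wall $W$ of tree-width at least $4(w(k)+1)$. In $W\cup L'$, contract each vertex outside $L'$ onto one of its neighbors in $W$, and call the result $\Gamma'$.

A linkage in $\Gamma'$ equivalent to $L'$ lifts to a linkage in $G$ equivalent to $L$. The lift meets only those members of $\mathcal I$ whose vertices were used in $\Gamma'$. Hence every such linkage contains all vertices of $\Gamma'$, and $\Gamma'$ has tree-width at most $w(k)$ by Theorem 2.1. Since $W$ has maximum degree three, each vertex of $\Gamma'$ represents at most four vertices of $W$. So $W$ has tree-width less than $4(w(k)+1)$, a contradiction.

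Now weight each vertex of $\Gamma$ by the number of vertices of $Y$ in the corresponding part. In any tree-decomposition there are at most $2k$ bags whose deletion leaves components of weight at most $|Y|/(2k)$. The lemma follows. ∎

**Lemma 3.2.** *There is an integer $q=q(k)$ such that no avoidable set is joined to the set of essential vertices by more than $q$ disjoint paths.*

*Proof.* Let $t=2\omega+1$ and $q_t=t$. For $j=t-1,\dots,0$ put
$$q_j=(j+1)(k+j)(q_{j+1}+2).$$
We show that $q=q_0$ works.

Suppose that an avoidable set $B$ is joined to the essential vertices by $q_0$ disjoint paths. We may assume that only their first vertices lie in $B$. Deleting those vertices leaves a set $\mathcal R_0$ of $q_0$ disjoint paths in $G-B$. Each starts at a neighbor of $B$ and ends at an essential vertex.

Among the linkages in $G-B$ equivalent to $L$, choose $L_0$ with the fewest edges outside $E(\mathcal R_0)$. Let $B_0$ be the vertex set of the component of $G-V(L_0)$ that includes $B$.

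For $j=1,\dots,t$ we construct a subpath $S_j$ of $L_0$, a linkage $L_j$ equivalent to $L$, the vertex set $B_j$ of a component of $G-V(L_j)$, and a set $\mathcal R_j\subseteq\mathcal R_{j-1}$. Writing $W_j=B_0\cup\dots\cup B_j$, we maintain the following.

1. The paths $S_1,\dots,S_j$ are disjoint and lie in $W_j$. Each of them meets every path of $\mathcal R_j$, and $|\mathcal R_j|\ge q_j$.
2. For $0\le i\le j$, the graph $L_0-V(S_1\cup\dots\cup S_j)$ is a subgraph of $L_i$, and $V(L_i)\subseteq V(L_0)\cup W_j$.

These hold for $j=0$. Assume that they hold for some $j<t$.

The set $W_j$ contains no essential vertex, so each $R\in\mathcal R_j$ has a first vertex $v_R$ outside $W_j$. This vertex has a neighbor in $B_i$ for some $i\le j$. As $B_i$ is a component of $G-V(L_i)$, we have $v_R\in V(L_i)$. By (1) and (2), $v_R$ lies in $L_0-V(S_1\cup\dots\cup S_j)$, which has at most $k+j$ components.

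Hence there are an index $i$ and one such component $P$ that serve for at least $q_{j+1}+2$ of the paths $R$. Let $v'$ and $v''$ be the first and last of the corresponding vertices $v_R$ along $P$. Let $\mathcal R_{j+1}$ consist of those paths, other than the two containing $v'$ and $v''$. Let $S_{j+1}$ be the subpath of $P$ strictly between $v'$ and $v''$.

By (2), $P$ is a subpath of $L_i$. Obtain $L_{j+1}$ from $L_i$ by replacing $S_{j+1}$ with a path in $G[B_i]$ from a neighbor of $v'$ to a neighbor of $v''$. Then $L_{j+1}$ is equivalent to $L$ and disjoint from $S_{j+1}$. Let $B_{j+1}$ be the component of $G-V(L_{j+1})$ that includes $S_{j+1}$. Conditions (1) and (2) hold for $j+1$, and the construction is complete.

Consider the graph $G_0$ formed by $L_0$ and the paths of $\mathcal R_0$. Let $\mathcal I$ be the set of components of the graph with vertex set $V(L_0)$ and edge set $E(L_0)\cap E(\mathcal R_0)$.

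Every linkage in $G_0$ equivalent to $L_0$ meets each $I\in\mathcal I$. This is clear if $I$ contains an end of a path of $L_0$. Otherwise a linkage avoiding $I$ would omit an edge of $E(L_0)\setminus E(\mathcal R_0)$, contrary to the choice of $L_0$. So Lemma 3.1 applies to $G_0$, $L_0$ and $\mathcal I$.

Each part meets at most one path of $\mathcal R_0$. Each part also meets at most two of $S_1,\dots,S_t$. Indeed, a subpath of $L_0$ meeting three of them would include one of them, and so would meet several paths of $\mathcal R_0$.

Choose $t$ paths of $\mathcal R_t$, and let $Y$ contain one vertex of each. After the deletion of any $\omega$ parts, some $S_i$ is intact, and so are at least $\omega+1$ of the chosen paths. By (1) these lie in a single component, which therefore contains more than half of $Y$. This contradicts Lemma 3.1. ∎

We can now prove the main result of this section.

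**Theorem 3.3.** *There is an integer $c=c(k)\ge1$ such that for every set $Y$ of essential vertices there is a set $X$ of at most $c$ vertices for which each component of $G-X$ contains at most $|Y|/(2k)$ vertices of $Y$.*

*Proof.* Define the *rank* of a set of vertices to be the largest number of disjoint paths from it to $Y$. Adding one vertex to a set raises its rank by at most one.

From each path of $L$ repeatedly cut off the shortest initial subpath of rank $q+1$. This partitions the path into subpaths of rank $q+1$, possibly followed by one of smaller rank that contains the end of the path. By Lemma 3.2 none of these subpaths is avoidable, so Lemma 3.1 applies. The components of $G-V(L)$ are avoidable and hence have rank at most $q$.

Take the at most $\omega$ parts provided by Lemma 3.1. For each of them, Menger's theorem gives at most $q+1$ vertices meeting all paths from that part to $Y$. Let $X$ be the union of these sets. A component of $G-X$ that meets $Y$ is disjoint from all the chosen parts, and so contains at most $|Y|/(2k)$ vertices of $Y$. Thus $c=\omega(q+1)$ works. ∎

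## 4 Shortening a linkage

We next show that a linkage has a short equivalent if its long subpaths are joined to one another by many short paths. The hypothesis concerns only the original linkage. It says nothing about the detours introduced along the way, which could accumulate. We control these by choosing all detours consistently.

**Lemma 4.1.** *For every $k$ there is a constant $M\ge1$ such that the following holds, with $c=c(k)$. Let $x$ be a length function on $G$, let $\sigma>0$, and let $L_0$ be a linkage of order at most $k$ whose vertices have length at most $\sigma$. Suppose that any two disjoint subpaths of one path of $L_0$, each of length at least $\sigma$, are joined in $G$ by $c+1$ disjoint paths, each of length at most $\sigma$. Then one can find in polynomial time a linkage equivalent to $L_0$ of length at most $M\sigma$.*

*Proof.* By scaling, assume $\sigma=1$. Call a path of $L_0$ *long* if its length is at least $3(c+1)$. Partition each long path into *intervals*, that is, subpaths of length between 1 and 3. There are at least $c+1$ of them, and we call the first $c+1$ the *anchors* of the path.

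Let $\tilde x$ be a perturbation of $x$ that preserves all strict inequalities between lengths of sets and gives distinct sets distinct lengths. For an interval $I$ and an anchor $A\ne I$ of the same path, let $F(I,A)$ be a set of $c+1$ disjoint paths from $I$ to $A$ of minimum total $\tilde x$-length. It can be found by a minimum cost flow computation, and $x(F(I,A))\le c+1$.

Let $U(I)$ consist of the vertices of $I$ and of all the $F(I,A)$. Let $H_0$ consist of the vertices of the paths of $L_0$ that are not long, together with $U(A)$ for every anchor $A$. Put
$$u=3+(c+1)^2,\qquad h=k(c+1)u,\qquad N=c+k(c+1)4^c+1,$$
$$m=2c+1,\qquad \ell=h+mNu+1,\qquad M=2mk(\ell+u).$$
Then $x(U(I))\le u$ and $x(H_0)\le h$. Let $U$ be the union of $H_0$ and all the sets $U(I)$.

Let $L$ be a linkage in $G[U]$ equivalent to $L_0$, with $x(L)>M$. We find another such linkage of length at most $x(L)-1$. Starting from $L_0$, at most $|V(G)|$ repetitions then prove the lemma.

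Every vertex of $U$ has length at most $u$. Hence some path of $L$ contains disjoint subpaths
$$T_1,B_1,T_2,B_2,\dots,T_m,B_m,$$
following one another without gaps, each of length at least $\ell$.

For each $i$, take an inclusion-minimal family of sets $U(I)$ covering $V(T_i)\setminus H_0$. It has at least $N$ members, and we select $N$ of them. By minimality, each selected member contains a vertex of $V(T_i)\setminus H_0$ lying in no other member selected for $i$; we call this its *private vertex*. Let $H$ be the union of $H_0$ and the sets selected for all $i$. Then $x(H)\le\ell-1$.

**Claim 1.** *Let $G'$ be an induced subgraph of $G$ that contains $H$ and all the $T_i$, and let $X\subseteq V(G')$ with $|X|\le c$. Then the paths $T_i$ disjoint from $X$ lie in at most $k$ components of $G'-X$.*

*Proof.* Call a component of $G'-X$ *anchored* if it includes an anchor. Two anchors of the same path are joined by $c+1$ disjoint paths within $H_0$. If both avoid $X$, they therefore lie in the same component. So at most $k$ components are anchored.

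Suppose that $T_i$ lies in a component $K$ that is not anchored. Let $U(I_1),\dots,U(I_N)$ be the sets selected for $i$, with private vertices $v_1,\dots,v_N\in K$. At least $N-c$ of the intervals $I_a$ avoid $X$. Consider one that does. Some anchor of its path avoids $X$, and so does one of the $c+1$ paths joining $I_a$ to that anchor. Thus $I_a$ lies in an anchored component and is disjoint from $K$. Consequently $v_a$ lies on $F_a:=F(I_a,A_a)$ for some anchor $A_a$.

Direct the paths of $F_a$ from $I_a$ to $A_a$. For each $z\in X$, record whether $F_a$ has an arc from $K$ to $z$, and whether it has an arc from $z$ to $K$. There are at most $4^c$ possible records and at most $k(c+1)$ anchors. By the choice of $N$, two indices $a\ne b$ have the same record and the same anchor $A$.

In $F_a$, replace the vertices in $K$ and the arcs incident with them by those of $F_b$. Every arc with exactly one end in $K$ has its other end in $X$. As the records agree, vertices outside $K$ keep their in- and out-degrees from $F_a$, while vertices in $K$ have those from $F_b$. In the resulting digraph all in- and out-degrees are at most one, the $c+1$ first vertices of $F_a$ have in-degree zero, and every vertex of out-degree zero lies in $A$. So it contains $c+1$ disjoint paths from $I_a$ to $A$.

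The minimality of $F_a$ gives $\tilde x(V(F_a)\cap K)\le\tilde x(V(F_b)\cap K)$. The reverse inequality holds by symmetry. Hence $V(F_a)\cap K=V(F_b)\cap K$, contrary to the privacy of $v_a$. ∎

**Claim 2.** *For some $i$, the subgraph induced by $(V(L)\setminus V(B_i))\cup H$ has a linkage equivalent to $L$.*

*Proof.* Choose initial segments $B_i'$ of the $B_i$, possibly empty and with as few vertices as possible in total, such that the subgraph $G'$ induced by
$$H\ \cup\ \Bigl(V(L)\setminus\bigcup_iV(B_i)\Bigr)\ \cup\ \bigcup_iV(B_i')$$
has a linkage equivalent to $L$. If some $B_i'$ is empty, the claim holds.

Otherwise, by minimality, the last vertex $z_i$ of each $B_i'$ is essential in $G'$. Apply Theorem 3.3 in $G'$ with $Y=\{z_1,\dots,z_m\}$ to obtain a set $X$. At least $m-c$ of the disjoint paths formed by $T_i$ followed by $B_i'$ avoid $X$. By Claim 1 they lie in at most $k$ components of $G'-X$. Therefore $m-c\le k\cdot m/(2k)=m/2$, which is false. ∎

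Using Theorem 2.2 for each $i$ in turn, we find a linkage as in Claim 2. It lies in $G[U]$, and its length is at most $x(L)-\ell+(\ell-1)$. This completes the proof. ∎

## 5 Raising the connectivity

The goal of this section is to establish the hypothesis of Lemma 4.1. One could repeatedly cut along a bottleneck and recurse, but a vertex might then be charged for many different cuts. Instead we handle all bottlenecks of nearly minimum size at once. Each round raises a measure of connectivity by a fixed amount, so boundedly many rounds suffice.

Throughout, $G$ and a length function $x$ are fixed.

**Definition.** For $A,B\subseteq V(G)$ and $s>0$, let $\gamma_s(A,B)$ be the maximum of $\sum_P(s-x(P))$ over all sets of disjoint paths $P$ from $A$ to $B$. A non-negative function $\lambda$ on $V(G)$ *$s$-separates* $A$ from $B$ if $(x+\lambda)(P)\ge s$ for every path $P$ from $A$ to $B$.

By linear programming duality and the integrality of minimum cost flows,
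$$\gamma_s(A,B)=\min\{|\lambda|:\lambda\text{ $s$-separates $A$ from $B$}\}.\tag{5.1}$$
The first lemma finds the optimal $\lambda$ closest to $A$.

**Lemma 5.1.** *Given $A,B$ and $s$, one can find in polynomial time a non-negative function $\lambda$ with $|\lambda|=\gamma_s(A,B)$ and the following property. If a vertex $v$ satisfies*
$$\gamma_s(A,B\cup\{v\})\le\gamma_s(A,B)+s/2,$$
*then every path from $A$ to $v$ has $(x+\lambda)$-length at least $s/2$.*

*Proof.* A *potential* is a pair of functions $p^-\le p^+$ from $V(G)$ to $[0,s]$ such that $p^-=0$ on $A$, $p^+=s$ on $B$, and $p^-(v)\le p^+(u)$ whenever $u$ and $v$ are adjacent. Put
$$\lambda_p(v)=\max\{0,\ p^+(v)-p^-(v)-x(v)\},$$
and call $|\lambda_p|$ the *cost* of $p$.

By induction along the path, every path from $A$ to $v$ has $(x+\lambda_p)$-length at least $p^+(v)$. In particular $\lambda_p$ $s$-separates $A$ from $B$. Conversely, let $\lambda$ $s$-separate $A$ from $B$, and let $d(v)$ be the $(x+\lambda)$-distance from $A$ to $v$. Then $p^+=\min\{s,d\}$ and $p^-=\min\{s,d-x-\lambda\}$ form a potential of cost at most $|\lambda|$. So the minimum cost is $\gamma_s(A,B)$.

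The pointwise maximum and minimum of two potentials are potentials. At each vertex, the two new values of $p^+-p^-$ have the same sum as the old values and lie between them. By convexity the sum of the costs does not increase. Hence there is a pointwise largest potential $f$ of minimum cost, and it can be found by linear programming. We return $\lambda_f$.

Let $v$ be as in the statement. Add a new vertex $v'$ of length $s/2$, adjacent only to $v$. If a set of disjoint paths from $A$ to $B\cup\{v'\}$ uses $v'$, then deleting $v'$ gives a set of paths to $B\cup\{v\}$ whose value is larger by $s/2$. Therefore $\gamma_s(A,B\cup\{v'\})=\gamma_s(A,B)$.

Take a minimum cost potential $p$ for $(A,B\cup\{v'\})$. Its restriction to $G$ must have minimum cost for $(A,B)$, and $\lambda_p(v')=0$. It follows that $f^+(v)\ge p^+(v)\ge p^-(v')\ge s/2$, as required. ∎

We cannot apply Lemma 5.1 to all pairs of sets. The next lemma supplies a small family of representatives.

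**Definition.** An *$\eta$-clump* is a set $T$ inducing a connected subgraph, with a distinguished vertex called its *root*. The other vertices form its *body*. We require that the body has length at least $\eta$ and less than $3\eta$.

**Lemma 5.2.** *Let $K$ be a connected graph whose vertices have length at most $\eta$. In polynomial time one can find $\eta$-clumps in $K$ with disjoint bodies, such that the vertices lying in no body have total length less than $2\eta$.*

*Proof.* Take a rooted spanning tree. While possible, choose a deepest vertex $v$ whose proper descendants have total length at least $\eta$. The subtree at each child of $v$ has length less than $2\eta$. A minimal collection of these subtrees with total length at least $\eta$ is the body of a clump with root $v$. Remove that body and continue. When the process stops, the remaining tree has length less than $2\eta$. ∎

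**Theorem 5.3.** *For every integer $b\ge1$ and rational $0<\sigma\le1$ there are constants $J,C$ and a polynomial-time procedure as follows. It asks $J$ times for a $y$-cut, each time with $y\ge x$ and $|y|\le C|x|$. It returns a set $S$, consisting of the answers and at most $C|x|$ further vertices, such that*

- *every vertex outside $S$ has length at most $\sigma$, and*
- *any two sets of length at least $\sigma$ contained in one component of $G-S$ are joined in $G$ by $b$ disjoint paths, each of length at most $\sigma$.*

*Proof.* Let $J=10b$ and $r=2J$. For $0\le j\le J$ put
$$s_j=5^{j-J}\sigma,\qquad \eta_j=(3r+2)^{j-J}s_0/8.$$
Note that $\eta_j\le s_j/8$. We construct sets $S_0\subseteq S_1\subseteq\dots\subseteq S_J$ with the following property.

> $(P_j)$ If $A$ and $B$ lie in one component of $G-S_j$ and $x(A),x(B)\ge\eta_j$, then $\gamma_{s_j}(A,B)\ge js_j/10$.

Here $\gamma$ is always computed in the whole graph $G$. Property $(P_J)$ gives the second conclusion for $S=S_J$, since a path contributes at most $\sigma$ to $\gamma_\sigma$, and contributes positively only if its length is less than $\sigma$.

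Let $S_0$ be the set of vertices of length greater than $\eta_0$. Then $|S_0|\le|x|/\eta_0$, the first conclusion holds, and $(P_0)$ is trivial. Suppose that $S_j$ has been constructed for some $j<J$, and write $s=s_j$ and $\eta=\eta_j$.

**Step 1.** Put $X_0=S_j$. For $i=1,\dots,r$, apply Lemma 5.2 to each component of $G-X_{i-1}$. Let $\mathcal T_i$ be the resulting family of clumps, let $Y_i$ be the set of their roots, and put $X_i=X_{i-1}\cup Y_i$. The sets $Y_1,\dots,Y_r$ are disjoint, and $|Y_i|\le|\mathcal T_i|\le|x|/\eta$. Every clump has length less than $4\eta\le s/2$.

**Step 2.** For each $i$ and each component of $G-X_{i-1}$, designate $r$ of the clumps of $\mathcal T_i$ in that component as *targets*, or all of them if there are fewer. Consider every pair consisting of a clump $T\in\mathcal T_i$ and a target $Z\in\mathcal T_i$ in the same component. If $\gamma_s(T,Z)\le Js$, let $\lambda_{T,Z}$ be the function given by Lemma 5.1 for $(T,Z)$. Let $y_0$ be the sum of $x$ and all these functions. Then
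$$|y_0|\le|x|+r^2Js|x|/\eta .$$

**Step 3.** Ask for a $y$-cut $D$, where $y=3y_0/s\ge x$. Put $S_{j+1}=X_r\cup D$.

The size bounds in the theorem follow, because $J$, $r$ and all the $s_j,\eta_j$ are constants. It remains to prove $(P_{j+1})$.

Suppose that it fails for $A$ and $B$. By (5.1), some $\lambda$ $5s$-separates $A$ from $B$ and satisfies
$$|\lambda|<(j+1)s/2\le Js/2 .$$
Put $z=x+\lambda$. For $v$ in the component of $G$ containing $A$, let $d(v)$ be the $z$-distance from $A$ to $v$, and let
$$I_v=[\,d(v)-z(v),\ d(v)\,].$$
The intervals of adjacent vertices intersect. So for a connected set $T$, the union $I_T$ of the intervals of its vertices is an interval of length at most $z(T)$. Moreover, $I_v$ contains $0$ when $v\in A$, and contains a number at least $5s$ when $v\in B$.

For $h=0,\dots,4$, let $\lambda_h(v)$ be the amount by which the length of $I_v\cap[hs,(h+1)s]$ exceeds $x(v)$, and zero if it does not. Put $\lambda_h=0$ on the other components of $G$. Then $\sum_h\lambda_h\le\lambda$. Any path $P$ with $I_P\supseteq[hs,(h+1)s]$ satisfies $(x+\lambda_h)(P)\ge s$.

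**Claim 1.** *For every $h$ we have $|\lambda_h|<js/10+s/2$.*

*Proof.* Each $\lambda_h$ $s$-separates $A$ from $B$. By $(P_j)$ and (5.1), $|\lambda_h|\ge js/10$ for all five values of $h$. Hence each $|\lambda_h|$ is less than $(j+1)s/2-4js/10=js/10+s/2$. ∎

**Claim 2.** *For some $i$ there are clumps $T,T',Z\in\mathcal T_i$ in one component of $G-X_{i-1}$, each of $z$-length at most $s$, such that $T$ meets $A$, $T'$ meets $B$, and $Z$ is a target.*

*Proof.* The sets $Y_i$ are disjoint, so we can choose $i$ with $\lambda(Y_i)\le|\lambda|/r\le s/4$. The sets $A$ and $B$ lie in one component $K$ of $G-X_{i-1}$. Each has length at least $\eta_{j+1}=(3r+2)\eta$, and so meets at least $r$ bodies of clumps in $K$. In particular $K$ has $r$ targets.

Among any $r$ of these disjoint bodies, one has $\lambda$-value at most $s/4$. The corresponding clump has $z$-length at most $s/2+s/4+s/4=s$. Apply this to the bodies meeting $A$, to those meeting $B$, and to those of the targets. ∎

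By Claim 2 we have $I_T\subseteq[0,s]$ and $I_{T'}\subseteq[4s,\infty)$. Also $I_Z\subseteq[2s,\infty)$ or $I_Z\subseteq[0,3s]$.

Assume first that $I_Z\subseteq[2s,\infty)$. Then $\lambda_1$ $s$-separates $T$ from $Z\cup B$. By Claim 1, and by $(P_j)$ applied to $T$ and $Z$,
$$\gamma_s(T,Z\cup B)<js/10+s/2\le\gamma_s(T,Z)+s/2 .$$
The first inequality also gives $\gamma_s(T,Z)\le Js$, so $\lambda_{T,Z}$ was included in $y_0$. By Lemma 5.1, every vertex of $B$ has $y_0$-distance at least $s/2$ from every vertex of $T$. Since $T$ meets $A$, some vertex of $A$ has $y$-distance at least $3/2$ from a vertex of $B$. But $A$ and $B$ lie in one component of $G-D$, a contradiction.

If instead $I_Z\subseteq[0,3s]$, then $\lambda_3$ $s$-separates $T'$ from $Z\cup A$. The same argument applies with $T'$ in place of $T$, and with $A$ and $B$ exchanged. This proves $(P_{j+1})$ and the theorem. ∎

*Proof of Theorem 2.5.* Let $c$ and $M$ be as in Lemma 4.1. Run the procedure of Theorem 5.3 with $b=c+1$ and $\sigma=1/(2M)$. Each path of a linkage in $G-S$ lies in one component of $G-S$. So every such linkage of order at most $k$ satisfies the hypothesis of Lemma 4.1, and that lemma gives an equivalent linkage of length at most $1/2$. ∎

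## 6 Finding a cut or a dense minor

We now supply the cuts requested by Theorem 2.5. In a general graph a $y$-cut may need $\Omega(|y|\log|y|)$ vertices. Given a transversal $R$, however, we can cut $G-R$ cheaply by Theorem 2.4. We then return most of $R$ to the graph, merging pieces a bounded number of times. If a merging step fails, it exhibits a dense minor, and that minor yields a witness.

Call a set of vertices *$\rho$-small* if any two of its vertices, equal or not, are joined by a path inside the set of $y$-length at most $\rho$.

**Lemma 6.1.** *Let $G$ have no $K_t$ minor, let $y$ be a length function, and let $\rho>0$. In expected polynomial time one can find a set $D$ with $|D|\le(2+4\beta)|y|/\rho$, and disjoint $\rho$-small sets such that each component of $G-D$ lies in one of them.*

*Proof.* Put into $D$, and delete, the at most $2|y|/\rho$ vertices of length greater than $\rho/2$. Give each remaining edge $uv$ the length $(y(u)+y(v))/2$, and apply Theorem 2.4 with $\Delta=\rho/2$. The parts are $\rho$-small.

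Add to $D$ every vertex $v$ whose ball of radius $y(v)$ meets more than one part. If an edge joins different parts, then an end of that edge with maximum length is added. The expected number of added vertices is at most $2\beta|y|/\rho$. Repeat the sampling until the number is at most twice this bound. ∎

**Lemma 6.2.** *Let $d\ge1$ be an integer and $\theta=(20d^3+1)^{-2d-1}$. Let $Q$ be a graph whose vertex set is partitioned into an independent set $W$ and a set $R$. In polynomial time one can find one of the following:*

1. *a graph $F$ with more than $d|V(F)|$ edges, and a subgraph of $Q$ that is either $F$, or $F$ with every edge subdivided once;*
2. *a set $R'\subseteq R$ with $|R'|\ge\theta|R|$, such that any two vertices in the same component of $Q[W\cup R']$ are joined within it by a path with at most five vertices.*

*Proof.* Repeatedly remove a vertex of degree at most $2d$, directing its remaining edges away from it. If the process gets stuck, we obtain (1). So we may assume that $Q$ is oriented with all out-degrees at most $2d$.

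Form $Q^+$ from $Q$ by adding an edge $uw$ whenever there is a vertex $v$ with $u\to v\to w$, or with $u\leftarrow v\to w$. In the latter case call $v$ a *source* of the edge.

Let $A\subseteq V(Q)$. The graph $Q^+[A]$ has at most $2d|A|$ edges of $Q$, at most $4d^2|A|$ edges of the first added kind, and at most $2d^2|A|$ edges with a source in $A$. All its other edges have sources outside $A$. Among these, greedily choose a maximal set with distinct sources. If it has more than $d|A|$ members, we obtain (1). Otherwise every such edge has one of at most $d|A|$ vertices as a source, so there are at most $2d^3|A|$ of them. Thus $Q^+[A]$ has at most $10d^3|A|$ edges, unless we obtain (1).

Consequently we may assume that we have ordered $V(Q)$ so that every vertex has at most $20d^3$ earlier neighbors in $Q^+$. Greedy coloring gives a set $R_1\subseteq R$ that is independent in $Q^+$, with $|R_1|\ge|R|/(20d^3+1)$. By the definition of $Q^+$, a common neighbor in $Q$ of two vertices of $R_1$ is an out-neighbor of both.

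For $r\in R_1$ let $O(r)$ be its set of out-neighbors in $W$. This is a clique of $Q^+$ of size at most $2d$. If it is non-empty, let $a(r)$ be its first vertex in the order.

Let each $w\in W$ choose $\phi(w)$, uniformly and independently, from among itself and its earlier neighbors in $Q^+$. Let $R'$ consist of those $r\in R_1$ for which $\phi(w)=a(r)$ for all $w\in O(r)$. Each $r\in R_1$ belongs to $R'$ with probability at least $(20d^3+1)^{-2d}$. The method of conditional expectations finds a choice with $|R'|\ge\theta|R|$.

If two vertices $r,r'\in R'$ have a common neighbor $w\in W$, then $a(r)=\phi(w)=a(r')$. Both $W$ and $R'$ are independent in $Q$. Hence a component of $Q[W\cup R']$ with at least two vertices of $R'$ contains a vertex adjacent to all its vertices in $R'$. Every other component is a star or a single vertex. So (2) holds. ∎

**Theorem 6.3.** *For every proper minor-closed class $\mathcal C$ and $\varepsilon>0$ there are a constant $C$ and an algorithm running in expected polynomial time with the following specification. Given $G$, a $\mathcal C$-transversal $R$ and a length function $y$, it returns either a witness against $y$, or a $y$-cut of size at most $\varepsilon|R|+C|y|$.*

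*Proof.* Some $K_t$ lies outside $\mathcal C$. By Mader's theorem [Mad], there is an integer $d_0\ge1$ such that every $F\in\mathcal C$ has at most $d_0|V(F)|$ edges. Let $d=2d_0$, and let $\theta$ be as in Lemma 6.2. Choose $N$ with $(1-\theta)^N\le\varepsilon$, and put $\rho_i=5^{i-N}$.

Apply Lemma 6.1 to $G-R$ with $\rho=\rho_0$. Let $\mathcal A_0$ be the family of small sets obtained. Let $D$ be the set obtained, together with all vertices of $R$ of length greater than $\rho_0$. Then $|D|\le C|y|$ for a constant $C$. Put $R_0=R\setminus D$.

For $i=0,\dots,N$ we maintain a set $R_i\subseteq R_0$ and a family $\mathcal A_i$ of disjoint $\rho_i$-small sets, all disjoint from $R_i$, such that

- $|R_i|\le(1-\theta)^i|R|$, and
- each component of $G-D-R_i$ lies in one member of $\mathcal A_i$.

For $i<N$, form a graph $Q$ whose vertices, called *nodes*, are the members of $\mathcal A_i$ and the singletons from $R_i$. Two nodes are adjacent if $G-D$ has an edge between them. Every node is $\rho_i$-small, and $\mathcal A_i$ is independent in $Q$. Apply Lemma 6.2 with $W=\mathcal A_i$.

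Suppose that outcome (2) holds, with a set $R'$. Put $R_{i+1}=R_i\setminus R'$. For each component of $Q[\mathcal A_i\cup R']$, make the union of its nodes a member of $\mathcal A_{i+1}$. These sets are $5\rho_i$-small, and both conditions are maintained. If we reach $i=N$, then $D\cup R_N$ is a $y$-cut of the required size.

Suppose instead that outcome (1) holds, with a graph $F$. Choose a root vertex in each node belonging to $V(F)$. For each edge $e$ of $F$, form a path $P_e$ in $G$ between the roots of its ends. The path runs through the first end, then through the subdividing node if there is one, and then through the second end, using length at most $\rho_i$ in each. Thus $y(P_e)\le3\rho_i\le1$.

We claim that the sets $V(P_e)$ form a witness against $y$. If not, some $\mathcal C$-transversal $Z$ misses $P_e$ for more than $|E(F)|/2>d_0|V(F)|$ edges $e$. Within each node of $V(F)$, the portions of these surviving paths all contain the root, so their union is connected. The subdividing nodes are distinct, and are not in $V(F)$. Hence the subgraph of $F$ formed by the surviving edges is a minor of $G-Z$. It has too many edges to belong to $\mathcal C$, a contradiction. ∎

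*Proof of Theorem 2.6.* Let $k$ be as in Lemma 2.3, and run the procedure of Theorem 2.5. Answer each of its $J$ requests by Theorem 6.3, with the given transversal $R$ and with $\varepsilon=1/(2J)$.

If a witness against some $y$ is found, return it. Since $y\ge x$, it is also a witness against $x$. Otherwise we obtain a set $S$ of size at most $|R|/2+C|x|$, for a constant $C$.

If $G-S\in\mathcal C$, return $S$. If not, Lemma 2.3 gives a linkage in $G-S$, and Theorem 2.5 gives an equivalent linkage $L'$ in $G$ with $x(L')\le1/2$. Since $G[V(L')]\notin\mathcal C$, every $\mathcal C$-transversal meets $V(L')$. The family consisting of this one set is a witness against $x$. ∎

## 7 The proof of Theorem 1.3

It remains to find a length function of small total length for which Theorem 2.6 returns a transversal. We use multiplicative updates, in the manner of Garg and Könemann [GK].

**Lemma 7.1.** *Let $C$ be the constant of Theorem 2.6. There is an algorithm running in expected polynomial time with the following specification. It is given an $n$-vertex graph $G\notin\mathcal C$, a $\mathcal C$-transversal $R$, and an integer $\kappa$ with $1\le\kappa\le n$. It either returns a $\mathcal C$-transversal of size at most $|R|/2+8C\kappa$, or reports failure. It never fails when $\kappa\ge\tau_{\mathcal C}(G)$.*

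*Proof.* Start with $g(v)=1$ for every vertex $v$. Apply Theorem 2.6 with $x=8\kappa g/|g|$. If it returns a transversal, we are done.

If it returns a witness, let $a(v)$ be the fraction of the members of the witness that contain $v$. Replace each $g(v)$ by $g(v)(1+a(v))$, and repeat. Report failure once the number of updates exceeds $5\kappa\ln n$. All numbers involved have polynomial encoding length.

Every member of a witness has $x$-length at most one. So $\sum_va(v)g(v)\le|g|/(8\kappa)$, and after $T$ updates
$$|g|\le n\,e^{T/(8\kappa)}.$$

Suppose that $Z$ is a transversal with $|Z|\le\kappa$. In each update $\sum_{v\in Z}a(v)\ge1/2$. Since $1+a\ge2^a$ for $0\le a\le1$, after $T$ updates we have $\prod_{v\in Z}g(v)\ge2^{T/2}$. Hence some vertex has $g(v)\ge2^{T/(2\kappa)}$. Comparing the two bounds gives
$$\Bigl(\frac{\ln2}{2}-\frac18\Bigr)T\le\kappa\ln n .$$
Thus $T\le5\kappa\ln n$, and the algorithm does not fail. ∎

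*Proof of Theorem 1.3.* If $G\in\mathcal C$, return the empty set. Otherwise do the following for each $\kappa=1,\dots,n$. Start with $R=V(G)$, and replace $R$ by the output of Lemma 7.1 a total of $\lceil\log_2n\rceil$ times. Abandon this value of $\kappa$ if a failure occurs. Return the smallest transversal found.

For $\kappa=\tau_{\mathcal C}(G)$ there is no failure, and the final transversal has size at most $1+16C\kappa$. The theorem holds with $\alpha=16C+1$. ∎

## 8 Fractional packing and tightness

In this section we prove Theorem 1.4. We need the vertex form of the region-growing lemma of Garg, Vazirani and Yannakakis [GVY], and we include the short proof.

**Lemma 8.1.** *Every graph with a length function $y$ has a $y$-cut of size at most $4|y|\ln(4|y|+1)$.*

*Proof.* Suppose that some component of the current graph has two vertices at $y$-distance greater than one. Let $v$ be one of them. For each $u$ in that component, let $d(u)$ be its $y$-distance from $v$ in the current graph, and let $I_u=[d(u)-y(u),d(u)]$. Let $\phi(r)$ be the sum of the lengths of the intervals $I_u\cap[0,r]$.

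We have $\phi(1/4)\ge1/4$ and $\phi(1/2)\le|y|$. Except at finitely many points, $\phi'(r)$ is the number of intervals containing $r$. So there is a non-exceptional $r\in(1/4,1/2)$ with $\phi'(r)\le4\ln(4|y|+1)\,\phi(r)$.

Put into the cut the vertices whose intervals contain $r$. They separate the set $\{u:d(u)<r\}$ from the remaining vertices, and any two vertices of this set have distance less than one. Remove the set and the new cut vertices, and repeat. The removed vertices have total length at least $\phi(r)$, so summing over all steps proves the bound. ∎

*Proof of Theorem 1.4.* Write $\nu=\nu_{\mathcal C}(G)$. We may assume that $G\notin\mathcal C$, so that $\nu\ge1$. By linear programming duality and a small perturbation, there is a length function $x$ with $|x|\le2\nu$ such that every subgraph outside $\mathcal C$ has length at least one.

Run the procedure of Theorem 2.5 with the value of $k$ from Lemma 2.3. Whichever cuts are supplied, the resulting set $S$ is a $\mathcal C$-transversal. Otherwise Lemma 2.3 and Theorem 2.5 would produce a subgraph outside $\mathcal C$ of length at most $1/2$.

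Supplying the cuts by Lemma 8.1 gives $|S|=O(\nu\log(\nu+1))$, which proves (1). If $G$ has no $K_t$ minor, we supply them by Lemma 6.1 with $\rho=1$ instead. Then $|S|=O(\nu)$, which proves (2).

For (3), let $d_0$ be as in the proof of Theorem 6.3. By a theorem of Erdős and Sachs [ES], there are a constant $\delta>0$ and arbitrarily large $4d_0$-regular graphs $G$, on $n$ vertices, with girth at least $\delta\log n$. Deleting a set $Z$ from such a graph leaves at least $2d_0n-4d_0|Z|$ edges. If $Z$ is a transversal, at most $d_0n$ edges remain. Thus $\tau_{\mathcal C}(G)\ge n/4$.

Every subgraph outside $\mathcal C$ contains a cycle, so $\nu\le n/(\delta\log n)$. Therefore $\tau_{\mathcal C}(G)=\Omega(\nu\log(\nu+1))$. Finally, $\nu$ is unbounded on these graphs by (1). ∎

The proofs of parts (1) and (2) use the class $\mathcal C$ only through Lemma 2.3. They therefore hold for every class defined by finitely many excluded topological minors.
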